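# Decay of correlations in gradient fields with non-convex single-well potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gradient fields are lattice models of interfaces and elastic networks. When the interaction potential is uniformly convex, their correlations decay like those of the Gaussian free field. For non-convex potentials, this has been established only in perturbative regimes or under bounds on the second derivative of the potential. We consider scalar or vector-valued fields whose potential has a single non-degenerate well and polynomial growth, at any temperature. We show that the covariance of the field is exactly the averaged Green function of a random walk among positive, time-independent conductances, which we construct by adding two components to the field. We deduce that height covariances are pointwise comparable to those of the free field in the interior of any domain. At zero tilt in dimension $d$, gradient covariances decay with exponent $d$ if the potential grows at least quadratically, and with every smaller exponent otherwise. The exponent $d$ cannot be improved for any of these potentials.

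**Keywords:** Decay of correlations; Dimensional reduction; Gradient Gibbs measure; Non-convex potential; Random conductance model

## 1 Introduction

A standard model for a fluctuating interface assigns a height to each lattice site and penalizes the differences between neighboring heights (Funaki, 2005). Fix $d\ge2$, $N\ge1$, a finite set $D\subset\mathbb Z^d$, and a boundary condition $\xi$. The field $\phi:\mathbb Z^d\to\mathbb R^N$ equals $\xi$ outside $D$, and has law

$$
\mathbb P_D^\xi(d\phi)=\frac1Z\exp\Big\{-\sum_{e\in E(D)}V(\|\nabla\phi(e)\|)\Big\}\prod_{x\in D}d\phi(x).\tag{1}
$$

Here $E(D)$ is the set of edges with an endpoint in $D$, and the inverse temperature is absorbed into the potential $V$.

If $V(r)=r^2/2$, then the first component $\phi^1$ is a Gaussian free field, and its covariance is the Green function $G$ of $D$. A basic question is whether other potentials produce the same correlations. That is, do we have

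$$
\operatorname{Cov}\big(\phi^1(x),\phi^1(y)\big)\asymp G(x,y),\qquad
\big|\operatorname{Cov}\big(\nabla\phi^1(e),\nabla\phi^1(e')\big)\big|\le \frac{C}{(1+|e-e'|)^{d}}\,?\tag{2}
$$

For $N=1$ and $0<c\le V''\le C$, the answer is yes. The representation of Helffer and Sjöstrand (1994) expresses covariances through a random walk whose time-dependent jump rates are the values of $V''$ (Naddaf and Spencer, 1997; Delmotte and Deuschel, 2005). Convex potentials with unbounded $V''$, and the corresponding walks, were studied by Andres and Taylor (2021) and Deuschel et al. (2025). Once $V$ is non-convex, however, some of these rates are negative, and the walk no longer exists.

Several authors have gone beyond convexity. Cotar and Deuschel (2012) proved decay of covariances for perturbations of convex potentials at high temperature, and Hilger (2020) did so at low temperature. Biskup and Spohn (2011) and Brydges and Spencer (2012) studied the case in which $e^{-V}$ is a mixture of Gaussian weights. Sellke (2024) bounded variances for a broad class of monotone potentials. The closest result to ours is that of Buchholz et al. (2026), who obtained decay of covariances at all temperatures by writing the model as a mixture of strictly convex ones. They assume that $V'(r)\ge\lambda r$ and that $V''$ is bounded.

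In this paper, we remove all assumptions on $V''$, and we allow both superquadratic and subquadratic growth. We obtain the first bound in (2) for this whole class. We obtain the second bound at zero tilt, with an arbitrarily small loss in the exponent in the subquadratic case. Both follow from a random conductance representation in which $V'(r)/r$ takes the place of $V''$.

The representation rests on the principle that two extra components of a field can be cancelled by a determinant. This is the dimensional reduction of Parisi and Sourlas (1979). It was developed for branched polymers by Brydges and Imbrie (2003) and Kenyon and Winkler (2009), and two extra degrees of freedom likewise supply the positivity in Royen's (2014) proof of the Gaussian correlation inequality. Bauerschmidt et al. (2021) derived related random walk identities for supersymmetric spin systems. We give a direct proof of the version that we need.

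Section 2 constructs the conductances. Height covariances are treated in Section 3, and gradient covariances in Section 4. We apply the results to two families of potentials in Section 5, and describe their limits in Section 6. All proofs are in the Appendix.

We write $\|\cdot\|$ for the Euclidean norm, $|\cdot|$ for the supremum norm on $\mathbb Z^d$, and $B(x,n)=\{z:|z-x|\le n\}$. Each edge $e=(e^-,e^+)$ points in a positive coordinate direction, $\nabla u(e)=u(e^+)-u(e^-)$, and $|e-e'|=|e^--e'^-|$. Unless stated otherwise, the positive constants $c$ and $C$ depend only on $d$, $N$, and the constants in Assumption 1 below.

## 2 A random conductance representation

### 2.1 Defining the conductances

All of our results on (1) hold under the following condition.

*Assumption 1: $V$ is continuously differentiable on $[0,\infty)$, the ratio $a(r)=V'(r)/r$ extends continuously to $r=0$, and*
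$$
\lambda(1+r)^{p-2}\le a(r)\le\Lambda(1+r)^m
$$
*for some $\lambda,\Lambda>0$, $p\in(0,2]$, and $m\ge0$.*

For $e\in E(D)$, let $b_e\in\mathbb R^D$ be the vector such that $\nabla u(e)=b_e^\top u$ whenever $u$ vanishes outside $D$. Given conductances $\kappa\in(0,\infty)^{E(D)}$, set

$$
L_\kappa=\sum_e\kappa_eb_eb_e^\top,\qquad G_\kappa=L_\kappa^{-1},\qquad K_\kappa(e,e')=b_e^\top G_\kappa b_{e'}.
$$

Thus $G_\kappa$ is the Green function of the walk that crosses $e$ at rate $\kappa_e$ and is killed outside $D$. We drop the subscript when $\kappa\equiv1$. Let $h_\kappa$ be the $\kappa$-harmonic extension of $\xi^1$, which minimizes $\sum_e\kappa_e\nabla u(e)^2$ among functions equal to $\xi^1$ outside $D$.

We now introduce an auxiliary field $\psi:\mathbb Z^d\to\mathbb R^2$ that vanishes outside $D$, and define

$$
r_e=\big(\|\nabla\phi(e)\|^2+\|\nabla\psi(e)\|^2\big)^{1/2},\qquad A_e=a(r_e).
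$$

With the same constant $Z$ as in (1), let

$$
\mathbb Q_D^\xi(d\phi,d\psi)=\frac{\det L_A}{Z(2\pi)^{|D|}}\exp\Big\{-\sum_{e\in E(D)}V(r_e)\Big\}\,d\phi\,d\psi.\tag{3}
$$

This measure is positive, since every $A_e$ is positive. We write $\mathbb E$ for integration against it.

### 2.2 An identity for contrasts of the field

Fix a contrast $\nu\in\mathbb R^{E(D)}$, and set

$$
W=\sum_e\nu_e\nabla\phi^1(e),\qquad R=\Big(W^2+\Big\|\sum_e\nu_e\nabla\psi(e)\Big\|^2\Big)^{1/2}.
$$

For a function $\Psi$ of the gradients of $\phi$, let $\partial_e\Psi$ be its derivative with respect to $\nabla\phi^1(e)$, and let $\partial\Psi=(\partial_e\Psi)_e$.

**Proposition 1.** *The measure (3) is a probability measure, and its $\phi$-marginal is (1). Let $\theta$ be bounded and continuous on $[0,\infty)$. Let $\Psi$ be a continuously differentiable function of $(\nabla\phi(e))_{e\in E(D)}$ such that $\Psi$ and $\partial\Psi$ grow at most polynomially. Then*

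$$
\mathbb E\big[W\theta(|W|)\,\Psi\big]=\mathbb E\Big[\theta(R)\big\{\Psi\,\nu^\top\nabla h_A+\nu^\top K_A\,\partial\Psi\big\}\Big].\tag{4}
$$

*In particular, if $\xi=0$, then*

$$
\operatorname{Cov}\big(\phi^1(x),\phi^1(y)\big)=\mathbb E\,G_A(x,y),\qquad x,y\in D.\tag{5}
$$

Identity (4) is elementary for Gaussian weights. After multiplication by $\det L_\kappa$, it becomes linear in the weight of each edge. It therefore survives when $e^{-V}$ is approximated by linear combinations of Gaussian weights, even if their coefficients are negative.

For illustration, take $N=1$, $D=\{0\}$, and $\xi=0$. Then $\det L_A=2d\,a(r)$, where $r^2=\phi(0)^2+\|\psi(0)\|^2$. Integrating (3) over $\psi(0)$ in polar coordinates gives
$$
Z^{-1}\int_{|\phi(0)|}^\infty2dV'(r)e^{-2dV(r)}dr=Z^{-1}e^{-2dV(|\phi(0)|)},
$$
which is (1). Both sides of (5) equal $2Z^{-1}\int_0^\infty r^2e^{-2dV(r)}dr$.

The conductances are dependent, and they need not be bounded away from zero or infinity. We will use only their one-edge moments.

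**Proposition 2.** *For every $e\in E(D)$ and every integer $k\ge1$,*
$$
\mathbb E\,r_e^{2k}\le C_k\big(1+\mathbb E\|\nabla\phi(e)\|^{2k}\big).
$$
*If $\xi=0$, then $\mathbb E\,r_e^{2k}\le C_k$. Moreover, if $\mathbb EA_e\le\Gamma$ and $\mathbb EA_e^{-1}\le\Gamma$ for all $e$, then*

$$
\Gamma^{-1}v^\top Gv\le\mathbb E\,v^\top G_Av\le\Gamma\,v^\top Gv,\qquad v\in\mathbb R^D.\tag{6}
$$

By Assumption 1, these bounds control all moments of $A_e$ and $A_e^{-1}$.

## 3 Pointwise bounds on height covariances

Inequality (6) compares quadratic forms, so it does not determine the size or the sign of an individual covariance. These can be recovered from (5), because $G_A$ is harmonic away from the diagonal.

**Proposition 3.** *Let $\xi=0$. For every finite $D$, and all $x,y$ such that $B(x,2|x-y|)\subset D$,*

$$
c\,G(x,y)\le\operatorname{Cov}\big(\phi^1(x),\phi^1(y)\big)\le C\,G(x,y).
$$

For $d\ge3$, such covariances are therefore positive and of order $(1+|x-y|)^{2-d}$. For $d=2$, they follow the logarithmic profile of $G$. The constants do not depend on the size or shape of $D$.

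## 4 Decay of gradient covariances

Differencing the bounds of Proposition 3 gives no additional decay, so gradients require a separate argument. It has three parts.

- We bound sums of $|K_\kappa|$ over translates of a pair of edges, for deterministic $\kappa$.
- We use shift invariance to turn these sums into a bound on a single covariance.
- We show that the term involving $h_A$ in (4) vanishes in infinite volume when the tilt is zero.

### 4.1 A deterministic bound on $K_\kappa$

For a box $B\subset D$, we measure the degeneracy of the conductances by

$$
M_\kappa(B)=1+\Big\{\frac1{|B|}\sum_{e\in E(B)}\big(\kappa_e^{2d}+\kappa_e^{-2d}\big)\Big\}^{1/(2d)}.
$$

**Proposition 4.** *Let $\ell\ge1$ be an integer, and suppose that $B^*=B(z,(4d+1)\ell)\subset D$. Let $e_1,\dots,e_J$ be distinct edges with both endpoints in $B(z,\ell)$. Let $e_1',\dots,e_J'\in E(D)$ be distinct edges with no endpoint in $B^*$. Then*

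$$
\sum_{j=1}^J\sqrt{\kappa_{e_j}\kappa_{e_j'}}\;\big|K_\kappa(e_j,e_j')\big|\le C\,M_\kappa(B^*)^{4d},
$$

*where $C$ depends only on $d$.*

The sum can have of order $\ell^d$ terms, and this is the source of the exponent $d$. The proof adapts to degenerate conductances the low-rank approximation of Bebendorf and Hackbusch (2003); see also Conlon et al. (2017).

### 4.2 Gibbs measures with zero tilt

A *gradient Gibbs measure* is a law $\mu$ for $\nabla\phi$ on $\mathbb Z^d$ with the following property: for each box $D$, the conditional law given the gradients outside $E(D)$ is (1) with $\xi=\phi$. We call $\mu$ *flat* if it is shift-invariant, its gradients have finite moments of all orders, and

$$
\mathbb E_\mu\|\phi(x)-\phi(0)\|^2=o(|x|^2)\quad\text{as }|x|\to\infty.\tag{7}
$$

For an ergodic measure with finite moments, (7) follows from the usual zero-tilt condition $\mathbb E_\mu\nabla\phi=0$. Flat measures exist for every $V$ that satisfies Assumption 1. Both facts are proved in Appendix A.6. We do not assume uniqueness.

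**Proposition 5.** *Let $\mu$ be flat. Let $s=d$ if $p=2$, and fix any $s<d$ if $p<2$. Let $W=\sum_e\nu_e\nabla\phi^1(e)$, where $\nu$ is finitely supported, and let $F(w)=w\theta(|w|)$, where $\theta$ is continuous and $|\theta|\le1$. Then, for every continuously differentiable function $\Psi$ of finitely many gradients with bounded derivatives,*

$$
\big|\operatorname{Cov}_\mu\big(F(W),\Psi\big)\big|\le C\sum_{e,e'}\frac{|\nu_e|\,\|\partial_{e'}\Psi\|_\infty}{(1+|e-e'|)^{s}}.\tag{8}
$$

*Here $C$ also depends on $s$ and on the moments of $\mu$. In particular,*
$$
\big|\operatorname{Cov}_\mu\big(\nabla\phi^1(e),\nabla\phi^1(e')\big)\big|\le C(1+|e-e'|)^{-s}.
$$
*On the other hand, for every edge $e$,*

$$
\sum_{x\in\mathbb Z^d}\big|\operatorname{Cov}_\mu\big(\nabla\phi^1(e),\nabla\phi^1(e+x)\big)\big|=\infty.\tag{9}
$$

By (9), no flat measure satisfies (8) with an exponent larger than $d$.

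## 5 Application to two families of potentials

### 5.1 A non-convex polynomial

For $\beta>0$ and $0<\delta<4/5$, let
$$
V(r)=\beta\Big\{\frac{1+\delta}2r^2-\frac12r^4+\frac16r^6\Big\}.
$$
Then $V''$ is unbounded, and it is negative at $r^2=3/5$. Also, $e^{-V}$ decays too quickly to be a mixture of Gaussian weights. However, $a(r)=\beta\{(r^2-1)^2+\delta\}$, so Assumption 1 holds with $p=2$. Propositions 3 and 5 give both bounds in (2), for every $\beta$.

### 5.2 Potentials with slow growth

Let $V(r)=\beta(1+r^2)^{p/2}$, where $0<p<2$. For $p<1$, this potential is concave at infinity; models of this type were considered by Brydges and Spencer (2012). Here $a(r)=\beta p(1+r^2)^{p/2-1}$, and Assumption 1 holds. Height covariances are pointwise comparable to $G$, and gradient covariances decay with every exponent below $d$.

## 6 Discussion

### 6.1 Even observables

The function $F$ in (8) is odd, and some such restriction is necessary. Biskup and Kotecký (2007) found a mixture of two Gaussian weights that has two distinct ergodic Gibbs measures with zero tilt. Their potential satisfies Assumption 1. The average of the two measures is flat, but a local observable that distinguishes them has covariances that do not tend to zero.

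### 6.2 Degenerate potentials

For $p<2$, we do not reach the endpoint $s=d$. The loss occurs at a single step, where $A_e^{-1}$ is replaced by its maximum over a box. Assumption 1 also excludes hard constraints and potentials with $a(0)=0$. Progress on these cases is likely to require information about the joint law of the conductances.

### 6.3 Non-zero tilt and double wells

Proposition 1 holds for any boundary condition. At non-zero tilt, however, the term involving $h_A$ remains in the limit, and our argument does not control it. For a double-well potential, $a$ changes sign, so (3) need not be a positive measure.

## Appendix

### A.1 Proof of Proposition 1

We begin with two lemmas.

**Lemma 1.** *The functions $\det L_\kappa$, $(\det L_\kappa)G_\kappa$, and $(\det L_\kappa)h_\kappa$ are affine in each $\kappa_e$.*

*Proof.* Obtain $\kappa'$ from $\kappa$ by adding $\delta$ to $\kappa_e$, and let $\rho=1+\delta K_\kappa(e,e)$. The rank-one update formulas give

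$$
\det L_{\kappa'}=\rho\det L_\kappa,\qquad
G_{\kappa'}=G_\kappa-\frac\delta\rho G_\kappa b_eb_e^\top G_\kappa,\qquad
h_{\kappa'}=h_\kappa-\frac\delta\rho\nabla h_\kappa(e)\,G_\kappa b_e.
$$

Multiplying the last two expressions by the first removes the denominator. ∎

Write $t_e=r_e^2/2$ and $t_0=R^2/2$. Let $t_e^\circ$ and $t_0^\circ$ denote their values at $\psi=0$.

**Lemma 2.** *Let $P_0(\phi)$ and $P(\kappa;\phi,\psi)$ be continuous, with at most polynomial growth in the fields. Suppose that $P$ is affine in each $\kappa_e$, and that*

$$
\int P_0\,e^{-\kappa_0t_0^\circ-\sum_e\kappa_et_e^\circ}\,d\phi=\iint P(\kappa;\phi,\psi)\,e^{-\kappa_0t_0-\sum_e\kappa_et_e}\,d\phi\,d\psi\tag{10}
$$

*for all $\kappa\in(0,\infty)^{E(D)}$ and for $\kappa_0=0$. Then*

$$
\int P_0\,\theta(|W|)\,e^{-\sum_eV(\|\nabla\phi(e)\|)}d\phi=\iint P(A;\phi,\psi)\,\theta(R)\,e^{-\sum_eV(r_e)}d\phi\,d\psi\tag{11}
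$$

*holds with $\theta\equiv1$. If (10) holds for all $\kappa_0\ge0$, with the same $P_0$ and $P$, then (11) holds for every bounded continuous $\theta$.*

*Proof.* Expand $P=\sum_{S\subset E(D)}P_S(\phi,\psi)\prod_{e\in S}\kappa_e$. For functions $g$ and $(f_e)$ on $[0,\infty)$, consider the identity

$$
\int P_0\,g(t_0^\circ)\prod_ef_e(t_e^\circ)\,d\phi
=\sum_S\iint P_S\,g(t_0)\prod_{e\in S}\{-f_e'(t_e)\}\prod_{e\notin S}f_e(t_e)\,d\phi\,d\psi.\tag{12}
$$

By (10), it holds when $g(t)=e^{-\kappa_0t}$ and $f_e(t)=e^{-\kappa_et}$. Both sides are linear in $g$ and in each $f_e$, so it holds for linear combinations of these exponentials.

We extend (12) in three steps. Dominated convergence applies in each, because $\sum_et_e$ grows quadratically in $(\phi,\psi)$.

1. Let $f$ be continuously differentiable with compact support in $[0,\infty)$. Then $-e^tf'(t)=q(e^{-t})$ for a continuous function $q$ on $[0,1]$. Choose polynomials $q_n\to q$ uniformly, and set $f_n(t)=\int_t^\infty e^{-u}q_n(e^{-u})du$. Each $f_n$ is a linear combination of decaying exponentials, and $|f_n-f|+|f_n'-f'|\le2\|q_n-q\|_\infty e^{-t}$. Hence (12) holds with every $f_e=f$.
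2. Let $f(t)=\exp\{-V(\sqrt{2t})\}$. By Assumption 1, $f$ and $f'$ are continuous and decay faster than any power. Apply Step 1 to $f(t)\chi(t/n)$, where $\chi$ is smooth, compactly supported, and equal to one near zero, and let $n\to\infty$.
3. A bounded continuous function on $[0,\infty)$ is a bounded pointwise limit of polynomials in $e^{-t}$. So if (10) holds for all $\kappa_0\ge0$, we may take $g(t)=\theta(\sqrt{2t})$.

Since $-f'(t_e)=A_ef(t_e)$, identity (12) is now (11). ∎

We turn to the proposition. Let
$$
b_0=\sum_e\nu_eb_e,\qquad \tilde L=L_\kappa+\kappa_0b_0b_0^\top,\qquad \rho=1+\kappa_0b_0^\top G_\kappa b_0.
$$
Abbreviate the exponential weights on the left and right of (10) by $w^\circ$ and $w$. Under $w$, the two components of $\psi$ are independent centered Gaussian vectors with precision matrix $\tilde L$. Since $\det\tilde L=\rho\det L_\kappa$,

$$
\frac{\det L_\kappa}{(2\pi)^{|D|}}\int w\,d\psi=\frac{w^\circ}\rho.\tag{13}
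$$

First take $\kappa_0=0$, so that $\rho=1$. For any bounded continuous $P_0$, (13) gives (10) with $P=(2\pi)^{-|D|}(\det L_\kappa)P_0$. By Lemma 2, the $\phi$-marginal of (3) is (1). In particular, (3) has total mass one.

Now let $\kappa_0\ge0$. Under the normalized weight $w^\circ$, the vector $\phi^1|_D$ is Gaussian with precision matrix $\tilde L$, and it is independent of the other components. The mean of $W$ is $\nu^\top\nabla h_\kappa/\rho$, and $\tilde L^{-1}b_0=G_\kappa b_0/\rho$. Therefore,

$$
\begin{aligned}
\int W\Psi\,w^\circ d\phi
&\overset{a.}{=}\frac1\rho\int\big\{\Psi\,\nu^\top\nabla h_\kappa+\nu^\top K_\kappa\partial\Psi\big\}w^\circ d\phi\\
&\overset{b.}{=}\iint\frac{\det L_\kappa}{(2\pi)^{|D|}}\big\{\Psi\,\nu^\top\nabla h_\kappa+\nu^\top K_\kappa\partial\Psi\big\}w\,d\phi\,d\psi.
\end{aligned}
$$

Step $a.$ is Gaussian integration by parts, and step $b.$ uses (13). The factor multiplying $w$ does not involve $\kappa_0$, and it is affine in each $\kappa_e$ by Lemma 1. Lemma 2 now gives (4).

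Finally, suppose that $\xi=0$. Then $h_A=0$ and $\mathbb E\phi=0$. Each height is a signed sum of gradients along a path to the complement of $D$. Taking $W=\phi^1(x)$, $\Psi=\phi^1(y)$, and $\theta\equiv1$ in (4) gives (5). ∎

### A.2 Proof of Proposition 2

Under the Gaussian weight with $\kappa_0=0$, the variable $\|\nabla\psi(e)\|^2$ has the law of $K_\kappa(e,e)\chi^2_2$. Hence (10) holds with $P_0=0$ and

$$
P=\det L_\kappa\big\{\|\nabla\psi(e)\|^{2k}-2kK_\kappa(e,e)\|\nabla\psi(e)\|^{2k-2}\big\}.
$$

It follows that

$$
\mathbb E\|\nabla\psi(e)\|^{2k}\overset{a.}{=}2k\,\mathbb E\big[K_A(e,e)\|\nabla\psi(e)\|^{2k-2}\big]\overset{b.}{\le}\frac{2k}\lambda\mathbb E(1+r_e)^{2k-p}\overset{c.}{\le}\varepsilon\,\mathbb Er_e^{2k}+C_{k,\varepsilon}\tag{14}
$$

for any $\varepsilon>0$. Step $a.$ uses Lemmas 1 and 2. Step $b.$ uses Assumption 1 and the bound $K_A(e,e)\le1/A_e$, which holds because $L_A\succeq A_eb_eb_e^\top$. Step $c.$ uses $p>0$.

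The moment $\mathbb Er_e^{2k}$ is finite, and $r_e^{2k}\le2^k(\|\nabla\phi(e)\|^{2k}+\|\nabla\psi(e)\|^{2k})$. Taking $\varepsilon=2^{-k-1}$ in (14) proves the first claim.

If $\xi=0$, then (3) is invariant under simultaneous rotations of the vectors $(\phi(x),\psi(x))\in\mathbb R^{N+2}$. Hence $\mathbb E\|\nabla\psi(e)\|^{2k}=c_{k,N}\mathbb Er_e^{2k}$, with $c_{k,N}>0$. Taking $\varepsilon=c_{k,N}/2$ proves the second claim.

For (6), let $j=\nabla(Gv)$. Then $v^\top u=\sum_ej_e\nabla u(e)$ for all $u$ vanishing outside $D$, and $\sum_ej_e^2=v^\top Gv$. Therefore,

$$
v^\top G_\kappa v=\max_u\sum_e\big\{2j_e\nabla u(e)-\kappa_e\nabla u(e)^2\big\}\le\sum_e\frac{j_e^2}{\kappa_e}.\tag{15}
$$

Setting $\kappa=A$ and taking expectations gives the upper bound. Inserting $u=Gv/\Gamma$ in the maximum gives the lower bound. ∎

### A.3 Proof of Proposition 3

We use the elliptic Harnack inequality and the maximal inequality of Andres et al. (2016), with both of their integrability exponents equal to $2d$.

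**Lemma 3** (Andres et al., 2016). *There are constants $C,\gamma,\ell_0$ and an increasing function $H$, all depending only on $d$, with the following property. If $\ell\ge\ell_0$, and $u\ge0$ is $\kappa$-harmonic on $B=B(z,\ell)$, then*

$$
\max_{B(z,\ell/(2d))}u\le H\big(M_\kappa(B)\big)\min_{B(z,\ell/(2d))}u,\qquad
u(z)\le\frac{C\,M_\kappa(B)^\gamma}{|B|}\sum_{w\in B}u(w).
$$

Let $n=|x-y|$, $\ell=\lfloor n/4\rfloor$, and $M=M_A(B(x,2n))$. By Proposition 2 and Jensen's inequality, each moment of $M$ is bounded by a constant. We first assume that $n$ exceeds a sufficiently large constant $n_0(d)$.

*Lower bound.* We follow the capacity argument of Littman et al. (1963). Let $\mathcal C_\kappa$ be the minimum of $\sum_e\kappa_e\nabla u(e)^2$ over functions equal to one on $B(x,n)$ and to zero outside $D$. For the minimizer $u$, the vector $L_\kappa u$ is nonnegative, has total mass $\mathcal C_\kappa$, and is supported on $S=\{z:|z-x|=n\}$. Also,
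$$
1=u(x)=\sum_{z\in S}G_\kappa(x,z)(L_\kappa u)(z).
$$
Thus $1/\mathcal C_\kappa$ lies between the minimum and the maximum of $G_\kappa(x,\cdot)$ on $S$.

The function $G_\kappa(x,\cdot)$ is harmonic on $B(z,\ell)$ for each $z\in S$. Since $d\ge2$, any two points of $S$ are joined within $S$ by a bounded number of steps of length at most $\ell/(2d)$. Applying Lemma 3 along such a chain gives an increasing function $\tilde H$ such that

$$
\tilde H\big(M_\kappa(B(x,2n))\big)^{-1}\le\mathcal C_\kappa\,G_\kappa(x,y)\le\tilde H\big(M_\kappa(B(x,2n))\big).\tag{16}
$$

In particular, $G(x,y)\asymp1/\mathcal C_1$, where $\mathcal C_1$ corresponds to $\kappa\equiv1$. Using the minimizer for $\mathcal C_1$ as a test function gives $\mathbb E\mathcal C_A\le C\mathcal C_1$. By Markov's inequality, with probability at least $1/2$ we have both $\mathcal C_A\le C\mathcal C_1$ and $M\le C$. On this event, (16) gives $G_A(x,y)\ge cG(x,y)$. The lower bound follows from (5), since $G_A(x,y)\ge0$.

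*Upper bound.* Let $\pi_x$ and $\pi_y$ be the uniform probability vectors on the disjoint boxes $B(x,\ell)$ and $B(y,\ell)$. Then

$$
\begin{aligned}
\mathbb EG_A(x,y)&\overset{a.}{\le}C\,\mathbb E\big[M^{2\gamma}\pi_x^\top G_A\pi_y\big]\\
&\overset{b.}{\le}C\,\mathbb E\big[M^{2\gamma}(\pi_x^\top G_A\pi_x+\pi_y^\top G_A\pi_y)\big]\\
&\overset{c.}{\le}C\big(\pi_x^\top G\pi_x+\pi_y^\top G\pi_y\big).
\end{aligned}
$$

In step $a.$, we apply the maximal inequality once in each argument of $G_A$. Step $b.$ holds because $G_A$ is positive definite. Step $c.$ combines (15) with the bound $\mathbb E[M^{2\gamma}/A_e]\le C$.

It remains to bound $\pi^\top G\pi$ for $\pi\in\{\pi_x,\pi_y\}$. Write $G=G'+G''$, where $G'$ is the Green function of $B(x,2n)$. The operator norm of $G'$ is at most $Cn^2$, so $\pi^\top G'\pi\le Cn^{2-d}$. A linear cutoff shows that $\mathcal C_1\le Cn^{d-2}$, and hence $n^{2-d}\le CG(x,y)$.

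The remainder $G''$ is nonnegative, and it is harmonic in each argument on $B(x,2n)$. The Harnack inequality gives $\pi^\top G''\pi\le CG''(x,y)\le CG(x,y)$. This proves the upper bound.

*The case $n\le n_0$.* Since $G_\kappa(x,\cdot)$ is superharmonic on $D$, neighbors $z,z'\in D$ satisfy
$$
G_\kappa(x,z')\ge\frac{\kappa_{zz'}}{\sum_{e\ni z'}\kappa_e}G_\kappa(x,z).
$$
Apply this along a shortest path from $x$ to $y$. For $\kappa\equiv1$, it gives $G(x,y)\ge cG(x,x)$. By the maximum principle and (6),
$$
\mathbb EG_A(x,y)\le\mathbb EG_A(x,x)\le CG(x,x)\le CG(x,y).
$$
Next, $1/G_A(x,x)$ is the capacity of $\{x\}$, so its mean is at most $C/G(x,x)$. With probability at least $1/2$, we therefore have $G_A(x,x)\ge cG(x,x)$, and all conductances touching the path lie in $[c,C]$. On this event, $G_A(x,y)\ge cG(x,x)\ge cG(x,y)$. ∎

### A.4 Proof of Proposition 4

The matrix $\Pi(e,e')=\sqrt{\kappa_e}K_\kappa(e,e')\sqrt{\kappa_{e'}}$ is an orthogonal projection. Consider its submatrix with rows $e_1,\dots,e_J$ and columns $e_1',\dots,e_J'$. The sum of the absolute diagonal entries of a matrix is at most the sum of its singular values, so it suffices to bound the latter.

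Let $M=M_\kappa(B^*)$. For $1\le i\le4d+1$, let $B_i=B(z,i\ell)$, and let $\mathcal E_i$ be the set of edges with both endpoints in $B_i$. Define
$$
\mathcal H_i=\big\{(\sqrt{\kappa_e}\,\nabla u(e))_{e\in\mathcal E_i}:\ u\text{ is }\kappa\text{-harmonic on }B^*\big\},
$$
with the Euclidean norm. Let $T_i:\mathcal H_{i+1}\to\mathcal H_i$ be the restriction map. Its norm is at most one.

*Step 1: an energy estimate.* Choose $\chi$ equal to one on $B_i$ and to zero where $|w-z|\ge(i+1)\ell$, with $|\nabla\chi|\le1/\ell$. For harmonic $u$, we have $\sum_e\kappa_e\nabla u(e)\nabla(\chi^2u)(e)=0$. Expanding this identity gives
$$
\sum_e\kappa_e\nabla(\chi u)(e)^2=\sum_e\kappa_eu(e^-)u(e^+)\nabla\chi(e)^2.
$$
Hence, with $\bar\kappa(w)=\sum_{e\ni w}\kappa_e$,

$$
\sum_{e\in\mathcal E_i}\kappa_e\nabla u(e)^2\le\frac1{\ell^2}\sum_{w\in B_{i+1}}\bar\kappa(w)u(w)^2.\tag{17}
$$

*Step 2: the singular values of $T_i$.* Let $q$ be a positive integer no larger than the side length of $B_{i+1}$. Partition $B_{i+1}$ into $q^d$ rectangles $Q$ whose side lengths differ by at most one. Suppose that $u$ has mean zero on each rectangle.

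Write $\|\cdot\|_{\alpha,Q}$ for the $\ell^\alpha$ norm over the sites or the internal edges of $Q$, with the sum divided by $|Q|$. Set $\alpha=4d/(2d-1)$ and $\alpha'=4d/(2d+1)$. Then

$$
\begin{aligned}
\sum_{w\in Q}\bar\kappa(w)u(w)^2&\overset{a.}{\le}|Q|\,\|\bar\kappa\|_{2d,Q}\|u\|_{\alpha,Q}^2\\
&\overset{b.}{\le}C(\ell/q)^2|Q|\,\|\bar\kappa\|_{2d,Q}\|\nabla u\|_{\alpha',Q}^2\\
&\overset{c.}{\le}C(\ell/q)^2\|\bar\kappa\|_{2d,Q}\|\kappa^{-1}\|_{2d,Q}\sum_{e\subset Q}\kappa_e\nabla u(e)^2\\
&\overset{d.}{\le}C\ell^2M^2q^{-1}\sum_{e\subset Q}\kappa_e\nabla u(e)^2.
\end{aligned}
$$

Steps $a.$ and $c.$ are Hölder's inequality. Step $b.$ is the discrete Sobolev–Poincaré inequality, which applies since $1/\alpha'-1/\alpha=1/(2d)<1/d$. For step $d.$, note that $|Q|\ge cq^{-d}|B^*|$, so each of the two norms is at most $Cq^{1/2}M$.

Sum over $Q$ and apply (17). We find that $T_i$ has norm at most $CMq^{-1/2}$ on a subspace of codimension at most $q^d$. Also, its rank is at most $|B_{i+1}|$. By the min–max principle, its singular values satisfy
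$$
\sigma_k(T_i)\le CMk^{-1/(2d)},\qquad k\ge1.
$$

*Step 3: composition.* Let $T=T_1\cdots T_{4d}$. The product inequality for singular values gives
$$
\sigma_{4d(k-1)+1}(T)\le\prod_{i=1}^{4d}\sigma_k(T_i)\le CM^{4d}k^{-2},
$$
so $\sum_k\sigma_k(T)\le CM^{4d}$.

If $v$ is supported on $\{e_1',\dots,e_J'\}$, then $\Pi v=\sqrt\kappa\,\nabla u$, where $u=G_\kappa\sum_e\sqrt{\kappa_e}v_eb_e$ is harmonic on $B^*$. Hence $v\mapsto(\Pi v)|_{\mathcal E_{4d+1}}$ is a contraction into $\mathcal H_{4d+1}$. Our submatrix is this contraction, followed by $T$, followed by a coordinate projection. The sum of its singular values is therefore at most $CM^{4d}$. ∎

### A.5 Proof of Proposition 5

Let $D=B(0,\tau)$, with $\tau$ large. Draw the boundary condition from $\mu$, and then draw $(\phi,\psi)$ from (3). By Proposition 1 and the Gibbs property, $\nabla\phi$ has law $\mu$. By Proposition 2, every moment of $A_e$ and $A_e^{-1}$ is bounded uniformly in $e$ and $\tau$.

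A subscript $z$ denotes translation by $z$, and $\operatorname{avg}_z$ denotes the average over $z\in B(0,\tau/2)$. Shift invariance and (4) give

$$
\mathbb E_\mu[F(W)\Psi]=\operatorname{avg}_z\mathbb E\big[\theta(R_z)\Psi_z\,\nu_z^\top\nabla h_A\big]+\operatorname{avg}_z\mathbb E\big[\theta(R_z)\,\nu_z^\top K_A\partial\Psi_z\big].\tag{18}
$$

*Step 1: the first term tends to zero.* The $L^8$ norm of $\phi^1(x)-\phi^1(0)$ is at most $C|x|$. Interpolating with (7), its $L^4$ norm is $o(\tau)$, uniformly over $|x|\le\tau+1$.

Fix $\varepsilon\in(0,1)$. Let $\chi$ take values in $[0,1]$, equal one outside $D$, vanish on $B(0,(1-\varepsilon)\tau)$, and satisfy $|\nabla\chi|\le C/(\varepsilon\tau)$. The function $u=\phi^1(0)+\chi\{\phi^1-\phi^1(0)\}$ has the same boundary values as $h_A$. Therefore,

$$
\mathbb E\sum_{e\in E(D)}A_e\nabla h_A(e)^2\overset{a.}{\le}\mathbb E\sum_{e\in E(D)}A_e\nabla u(e)^2\overset{b.}{\le}C\varepsilon\tau^d+\varepsilon^{-2}o(\tau^d).
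$$

Step $a.$ holds because $h_A$ minimizes the energy. For step $b.$, write
$$
\nabla u(e)=\chi(e^+)\nabla\phi^1(e)+\nabla\chi(e)\{\phi^1(e^-)-\phi^1(0)\},
$$
and apply the Cauchy–Schwarz inequality. The first summand vanishes on all but $O(\varepsilon\tau^d)$ edges.

Since $\varepsilon$ is arbitrary, the expected energy of $h_A$ is $o(\tau^d)$. Also, $\mathbb E[\Psi_z^2/A_e]$ is bounded uniformly in $z$, $e$, and $\tau$. By the Cauchy–Schwarz inequality, the first term in (18) tends to zero.

*Step 2: the second term.* Fix $e,e'$, and let $n=|e-e'|$. We claim that

$$
\limsup_{\tau\to\infty}\ \operatorname{avg}_z\mathbb E|K_A(e+z,e'+z)|\le C(1+n)^{-s}.\tag{19}
$$

For $n<10d$, this follows from $|K_A(e,e')|\le(A_eA_{e'})^{-1/2}$.

Otherwise, let $\ell=\lfloor n/(10d)\rfloor$. Cover $B(0,\tau/2)$ by at most $C(\tau/\ell)^d$ boxes $B(z_0,\ell-1)$ with centers in $B(0,\tau/2)$. For each box, let $B^*=B(z_0+e^-,(4d+1)\ell)$, which lies in $D$ when $\tau$ is large. As $z$ ranges over the box, the edges $e+z$ lie in $B(z_0+e^-,\ell)$, and the edges $e'+z$ do not touch $B^*$. Proposition 4 gives

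$$
\sum_{z\in B(z_0,\ell-1)}|K_A(e+z,e'+z)|\le C\,M_A(B^*)^{4d}\,Y,
$$

where $Y$ is the maximum of $A^{-1}$ over these $O(\ell^d)$ edges.

All moments of $M_A(B^*)$ are bounded. If $p=2$, then $Y\le1/\lambda$. If $p<2$, then $(\mathbb EY^2)^{1/2}\le(\mathbb EY^k)^{1/k}\le C_k\ell^{d/k}$ for any $k\ge2$, and we choose $k$ with $d/k\le d-s$. Taking expectations and summing over the boxes proves (19).

Letting $\tau\to\infty$ in (18) bounds $|\mathbb E_\mu[F(W)\Psi]|$ by the right-hand side of (8). The case $\Psi\equiv1$ shows that $\mathbb E_\mu F(W)=0$. This proves (8).

*Step 3: non-summability.* Without loss of generality, $e$ points in the first coordinate direction. Let $\nu$ be supported on translates of $e$, and take $\theta\equiv1$ and $\Psi=W$ in (18). By Step 1,
$$
\operatorname{Var}_\mu W=\lim_{\tau\to\infty}\operatorname{avg}_z\mathbb E\,\nu_z^\top K_A\nu_z.
$$
By (6), each term is comparable to $\nu_z^\top K\nu_z$. The matrix $K$ is the orthogonal projection onto gradients of functions supported in $D$, and these projections increase with $D$. Hence, uniformly in $z\in B(0,\tau/2)$,

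$$
\nu_z^\top K\nu_z\longrightarrow\int_{[-\pi,\pi]^d}|\hat\nu(k)|^2\omega(k)\frac{dk}{(2\pi)^d},\qquad
\omega(k)=\frac{\sin^2(k_1/2)}{\sum_j\sin^2(k_j/2)}.
$$

Suppose that the sum in (9) is finite. Then $(\nabla\phi^1(e+x))_x$ has a continuous spectral density. Since $\nu$ is arbitrary, this density lies between $c\omega$ and $C\omega$ away from the origin. But $\omega=1$ on the first coordinate axis and $\omega=0$ on the second, which contradicts continuity at the origin. ∎

### A.6 Details on flat Gibbs measures

*Ergodic measures with zero tilt satisfy (7).* Let $U_j$ be the unit shift in direction $j$, acting on $L^2(\mu)$. Let $\eta_j$ be the gradient on the edge leaving the origin in that direction. By the mean ergodic theorem, $n^{-1}\sum_{k<n}U_j^k\eta_j$ converges in $L^2$ to $\mathsf P_j\eta_j$, where $\mathsf P_j$ projects onto the $U_j$-invariant functions.

Since $\eta$ is a gradient, $(U_i-I)\eta_j=(U_j-I)\eta_i$. Applying $\mathsf P_j$ gives $(U_i-I)\mathsf P_j\eta_j=0$ for every $i$. By ergodicity, $\mathsf P_j\eta_j=\mathbb E_\mu\eta_j=0$. This is (7) along the coordinate axes, and the general case follows from shift invariance and the triangle inequality.

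*Flat measures exist.* Take the law of $\nabla\phi$ under $\mathbb P^0_{B(0,\tau)}$, and average it over translations by $z\in B(0,\tau/2)$. By Proposition 2, these laws are tight, and each moment is uniformly bounded. Any limit point is shift-invariant and has finite moments. It is a Gibbs measure, because for each box the law (1) depends continuously on finitely many exterior gradients.

Finally, (5) and (6) bound $\mathbb E\|\phi(x)-\phi(y)\|^2$ by a constant times the effective resistance between $x$ and $y$. This resistance is at most $d|x-y|$. The bound passes to the limit and implies (7). ∎
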